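# EXCEPTIONAL DEHN FILLINGS AT DISTANCE THREE OR MORE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose a hyperbolic 3-manifold $M$ has two non-hyperbolic Dehn fillings $M(r_1)$ and $M(r_2)$, both with infinite fundamental group. We show that if $\Delta=\Delta(r_1,r_2)\ge 3$, then the volume of $M$ is at most a universal constant, so that all such manifolds are Dehn fillings of finitely many. Small Seifert fibered fillings are allowed. If one filling is Seifert fibered and $\Delta\ge4$, then with finitely many exceptions $M$ belongs to an explicit family of fillings on the exterior of the 2-bridge link $3/10$ or of the Whitehead sister link.

## §1. Introduction

Let $M$ be a compact, connected, orientable 3-manifold whose boundary is a non-empty union of tori, and let $T_0$ be one of these tori. For a slope $r$ on $T_0$, write $M(r)$ for the result of Dehn filling along $r$. Write $\Delta=\Delta(r_1,r_2)$ for the geometric intersection number of two slopes. A manifold is *hyperbolic* if its interior has a complete hyperbolic metric of finite volume. If $M$ is hyperbolic and $M(r)$ is not, then $r$ is *exceptional*. By geometrization, $M(r)$ then contains an essential sphere, disk, annulus or torus, or is a small Seifert fiber space.

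When both fillings contain such surfaces, intersection graphs have given sharp bounds on $\Delta$; see [Go]. They have also identified the manifolds near those bounds. Gordon and Wu [GW1], [GW2] proved that if $M(r_1)$ is annular, $M(r_2)$ is annular or toroidal, and $\Delta\ge4$, then $M$ is one of three manifolds $M_1,M_2,M_3$. These are the exteriors of the Whitehead link, the 2-bridge link $3/10$, and the Whitehead sister link. Pairs of toroidal fillings with $\Delta\ge4$ are classified in [GW3], and Lee and Teragaito [LT] restricted $\partial M$ for annular and toroidal fillings with $\Delta=3$.

Much less is known when a filling is a small Seifert fiber space. For arbitrary exceptional slopes on a one-cusped manifold, Lackenby and Meyerhoff [LM] proved that $\Delta\le8$. Agol [Ag2] proved that $\Delta\ge6$ forces bounded volume and occurs only finitely often. See also [GHMTY] and [BGZ2]. These results leave open the structure of the examples at distances 3, 4 and 5, where there are infinite families.

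Call an exceptional slope $r$ *infinite* if $\pi_1(M(r))$ is infinite. This excludes only the spherical fillings, and is no restriction when $b_1(M)\ge2$. Our main result is the following.

**Theorem 1.1.** *There is a constant $V$ such that if a hyperbolic manifold $M$ has two infinite exceptional slopes $r_1,r_2$ with $\Delta(r_1,r_2)\ge3$, then $\operatorname{vol}(M)\le V$.*

The number 3 cannot be lowered, since there are examples with $\Delta=2$ and arbitrarily many cusps [Go, §5]. We deduce in Theorem 6.2 that all the manifolds in Theorem 1.1 are obtained by Dehn filling from finitely many of them.

At distance at least 4 the Seifert fibered examples can be named. Let $\mathcal M$ be the magic manifold of [GW1], the exterior of the three-component chain link. With the slope conventions of Martelli and Petronio [MP], we have $M_1=\mathcal M(1)$, $M_2=\mathcal M(-1/2)$ and $M_3=\mathcal M(-4)$.

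**Theorem 1.2.** *Suppose $r_1,r_2$ are infinite exceptional slopes on a hyperbolic manifold $M$, with $M(r_1)$ Seifert fibered and $\Delta(r_1,r_2)\ge4$. Apart from finitely many triples $(M,r_1,r_2)$, one of the following holds for some integer $n$.*

*(1) $\Delta=4$, $M=\mathcal M(-1/2,n)$, and $M(r_2)$ is also Seifert fibered.*

*(2) $\Delta=5$, $M=\mathcal M(-4,n)$ or $\mathcal M(-4,-1+1/n)$, and $M(r_2)$ is toroidal and not Seifert fibered.*

*Each case occurs infinitely often.*

Martelli and Petronio found these families, and noted that they knew of no infinite families with larger distances. Theorem 1.2 shows that for infinite slopes there are none.

We do not compute $V$, and we have not been able to include fillings with finite fundamental group. Two such fillings are at distance at most 3 by [BZ], but our method says nothing about one finite and one infinite filling. The hypothesis enters only through Lemma 2.1.

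Here is an outline of the proof. Throughout, $\alpha$ denotes 1 or 2. An infinite exceptional slope $r_\alpha$ bounds a singular $\pi_1$-injective surface $F_\alpha$, with $n_\alpha$ boundary curves on $T_0$ and $-\chi(F_\alpha)\le n_\alpha$. The two boundaries cross $\Delta n_1n_2$ times, and the crossings are paired by arcs of intersection. These arcs are not disjoint, so there are no intersection graphs. Instead we regard the arcs as vectors over a division ring. In a Kleinian group of infinite covolume they are nearly independent, and an inequality of Hanna Neumann type allows at most $2n_1n_2$ crossings. If the volume of $M$ is large, the parts of the surfaces near $T_0$ lie in such a group.

Section 2 constructs the surfaces. Section 3 contains the linear algebra. Its use of leading terms follows Mineyev's proof [Mi] of the Hanna Neumann conjecture, which was proved independently by Friedman [Fr].

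Section 4 proves the inequality in infinite covolume. Division rings and separability were combined for a similar purpose by Antolín and Jaikin-Zapirain [AJ]. The construction of $\ell^2$-cocycles from functions on the sphere at infinity is familiar from [BP].

Section 5 proves Theorem 1.1 by passing to a geometric limit, as in [Ag2]. Section 6 proves Theorem 1.2 and gives further consequences.

## §2. Preliminary Lemmas

**Lemma 2.1.** *Let $r$ be an infinite exceptional slope on $T_0$. There are a compact, connected, orientable surface $F$ and a $\pi_1$-injective map $f:(F,\partial F)\to(M,\partial M)$ such that exactly $n\ge1$ components of $\partial F$ are sent to $T_0$, each to a curve of slope $r$, and $0<-\chi(F)\le n$.*

*Proof.* Either $M(r)$ contains an essential sphere, disk, annulus or torus, or it is an irreducible Seifert fiber space with infinite fundamental group. In the second case a finite cover is a circle bundle containing an essential torus. So in every case some finite cover $W$ of $M(r)$ contains an essential surface $\widehat F$ with $\chi(\widehat F)\ge0$. If $W$ is reducible, take $\widehat F$ to be a sphere.

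The preimage $M'$ of $M$ in $W$ is hyperbolic, and $W-M'$ consists of solid tori whose meridians project homeomorphically to curves of slope $r$. Among essential surfaces of its topological type, choose $\widehat F$ to meet these solid tori in the least number $n$ of meridian disks. Then $n\ge1$, since $M'$ is hyperbolic.

The surface $F=\widehat F\cap M'$ is incompressible, because surgery along a compressing disk would lower $n$. Hence it is $\pi_1$-injective. It is not a disk. If it were an annulus it would be boundary parallel in $M'$, and $\widehat F$ would be a sphere bounding a ball. Thus $0>\chi(F)\ge-n$. Now project $F$ to $M$. □

From now on we identify $M$ and $F$ with their interiors when discussing geometry, and we take $f$ to be pleated [Ag1, Lemma 4.1]. Thus $F$ has a complete hyperbolic metric of area at most $2\pi n$, and $f$ is proper and 1-Lipschitz. By [Ag1, Theorem 5.1], $r$ has length at most 6 on the boundary of any embedded cusp neighborhood of $T_0$.

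The next lemma collects known facts. All Kleinian groups in this paper are torsion-free.

**Lemma 2.2.** *Let $H$ be a finitely generated Kleinian group of infinite covolume.*

*(1) $H$ is isomorphic to a geometrically finite Kleinian group with non-empty domain of discontinuity, by an isomorphism under which parabolic elements correspond.*

*(2) $H$ is locally indicable, and each finitely generated subgroup is an intersection of subgroups of finite index.*

*(3) If $H$ is geometrically finite, then so is every finitely generated subgroup.*

*(4) If $H$ is geometrically finite and $o\in\mathbb H^3$, then $\sum_{h\in H}e^{-a\,d(o,ho)}<\infty$ for some $a<2$.*

*Proof.* (1) is Thurston's hyperbolization theorem, applied to a relative compact core. For this and for (3), see [Mo]. In (2), a non-trivial finitely generated subgroup has a compact core with a boundary component of positive genus, so it maps onto $\mathbb Z$. The separability is proved in [Ag3, §9]. (4) is due to Sullivan [Su] and Tukia [Tu]. □

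Fix a Margulis constant $\mu$. Let $\mathcal T$ be a collection of components of the $\mu$-thin part of $M$, consisting of all the cusps and some tubes of radius at least 10. Put $M^\circ=M-\bigcup\mathcal T$. The *depth* of a point of $M$ is its distance from $M^\circ$.

We want to trim $F$ so that it lies in $M^\circ$. Suppose $F^\circ\subset F$ is a compact subsurface, and $f^\circ:(F^\circ,\partial F^\circ)\to(M^\circ,\partial M^\circ)$ is homotopic in $M$ to $f|F^\circ$. Then $f^\circ$ lifts to a map into $\mathbb H^3$ from the preimage of $F^\circ$ in the universal cover $\widetilde F$.

**Definition 2.3.** A component $b$ of $\partial F^\circ$ is *good* if the following hold.

(i) $f^\circ(b)$ lies on the torus of $\partial M^\circ$ corresponding to $T_0$, and represents the slope $r$.

(ii) If $\beta\subset\widetilde F$ is a lift of $b$, then no other component of the preimage of $\partial F^\circ$ is mapped to the same horosphere as $\beta$.

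**Lemma 2.4.** *There are constants $B,C>1$, depending only on $\mu$, with the following property. One can choose $F^\circ$, a decomposition of $F^\circ$ into disk cells, at most three meeting at any point, and a smooth map $f^\circ$ with $(f^\circ)^{-1}(\partial M^\circ)=\partial F^\circ$, so that:*

*(1) no component of $F^\circ$ is a disk, and $-\chi(F^\circ)\le \frac{21}{20}n$;*

*(2) at least $\frac{19}{20}n$ components of $\partial F^\circ$ are good;*

*(3) any two points of a cell are joined in that cell by a path whose image has length less than $B$;*

*(4) at most $Cn$ cells have images meeting the $3B$-neighborhood of the thick part of $M$.*

*Proof.* Take $B=100$. Within distance $3B+10$ of the thick part of $M$, the injectivity radius is at least some $\nu=\nu(\mu)>0$. Since $f$ is $\pi_1$-injective and 1-Lipschitz, the injectivity radius of $F$ is at least $\nu$ on the preimage of this region. Take a locally finite decomposition of $F$ into disks of intrinsic diameter at most $1/10$, at most three meeting at any point, with at most $Cn$ of them meeting the $\nu$-thick part. The Voronoi decomposition of a suitable generic net will do. Every union of cells is a subsurface.

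Form the union of the cells containing a point of depth at least 1. Let $K$ consist of those components of this union which contain a point of depth at least 5. Then $K$ contains the ends of $F$, and the points of $\partial K$ have depth between $0.9$ and $1$. Each component of $K$ is mapped into a single member of $\mathcal T$. Its image in $\pi_1(F)$ is therefore abelian, hence trivial or cyclic.

Let $R$ be obtained from $K$ by adding all disks, and all neighborhoods of cusps, that are bounded by components of $\partial K$. Each component of $R$ is a disk, an essential non-peripheral annulus, or a neighborhood of a cusp. Let $F^\circ$ be the closure of $F-R$. It is compact and has no disk components.

A disk component of $R$ contains a point at distance at least 4 from its boundary, so its area is at least $2\pi(\cosh4-1)>40\pi$. There are thus at most $n/20$ such disks, which proves (1).

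Points of $F^\circ$ have depth less than 5. Compose $f$ with the nearest point retraction to $M^\circ$, which is $2e^5$-Lipschitz at these depths, and perturb slightly. This gives $f^\circ$ satisfying (3) and (4).

The $n$ cusps of $F$ over $T_0$ give $n$ components $b$ of $\partial F^\circ$ satisfying 2.3(i). Let $\beta$ be a lift of such a $b$, and suppose that $\beta'$ is mapped to the same horosphere. If $\beta'$ is a line, then the stabilizers of $\beta$ and $\beta'$ in $\pi_1(F)$ commute, because $f$ is $\pi_1$-injective. So $\beta'$ covers a curve parallel to $b$. By the construction of $R$ that curve is $b$, and hence $\beta'=\beta$.

Thus $b$ can fail to be good only if $\beta$ shares its horosphere with the boundary of a lifted disk of $R$. By what we have just shown, the boundary of such a disk shares its horosphere with at most one line $\beta$. So each disk of $R$ spoils at most one $b$, which proves (2). □

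## §3. A Counting Lemma

Let $H$ be a countable locally indicable group, and let $\mathcal U(H)$ be the algebra of operators affiliated with its von Neumann algebra. Let $D$ be the division closure of $\mathbb C[H]$ in $\mathcal U(H)$. Jaikin-Zapirain and López-Álvarez [JL] proved that $D$ is a division ring, and that it is Hughes-free.

Being locally indicable, $H$ has a Conradian left order, which we fix. Let $\mathbb C((H))$ be the space of formal sums $\sum m_hh$ with well-ordered support. For $m\ne0$, let $v(m)$ be the least element of the support of $m$. We use the following theorem of Gräter, which builds on work of Dubrovin. The final property is called $v$-compatibility in [Gr].

**Theorem 3.1.** ([Gr, Theorem 8.1 and its proof, and Corollary 8.3]) *Left multiplication by $\mathbb C[H]$ on $\mathbb C((H))$ extends to an action of the ring $D$. For non-zero $d\in D$ and non-zero $m,m'\in \mathbb C((H))$, we have $v(m)\le v(m')$ if and only if $v(dm)\le v(dm')$.*

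Let $H_0$ be a normal subgroup of finite index, and put $\overline H=H/H_0$. Let $D_0\subset D$ be the division closure of $\mathbb C[H_0]$. It is also the division closure of $\mathbb C[H_0]$ in $\mathcal U(H_0)$.

**Lemma 3.2.** *(1) $D_0$ preserves the set of series supported on any given coset $H_0h$.*

*(2) $D=\bigoplus_h D_0h$, where $h$ runs over coset representatives.*

*(3) If $d\in D_0$ and $m\in\mathbb C((H))$ are non-zero, then $v(dm)\in H_0\,v(m)$.*

*Proof.* (1) The elements of $D$ that commute with the projection to a given coset form a division subring containing $\mathbb C[H_0]$.

(2) Applying the summands to $1\in\mathbb C((H))$ and using (1), we see that the sum is direct. It is a subring of $D$ of finite dimension over $D_0$. Hence it is a division ring, and so it equals $D$.

(3) Put $h=v(m)$. By Theorem 3.1 we have $v(dm)=v(dh)$, which lies in $H_0h$ by (1). □

If $U$ is a $D_0$-subspace of a left $D$-vector space and $g\in H$, then $gU$ is a $D_0$-subspace depending only on the image of $g$ in $\overline H$.

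**Lemma 3.3.** *Let $U_1,U_2$ be $D_0$-subspaces of a finite-dimensional left $D$-vector space. Then, with dimensions taken over $D_0$,*
$$\sum_{g\in\overline H}\dim(U_1\cap gU_2)\le\dim U_1\cdot\dim U_2 .$$

*Proof.* Identify the space with $D^k$. For $\xi\neq0$, let $j$ be the first index with $\xi_j\ne0$, and define the *leading term* of $\xi$ to be $(j,v(\xi_j\cdot1))$. Its *position* is its image in the finite set
$$E=\{1,\dots,k\}\times (H_0\backslash H),$$
on which $\overline H$ acts freely. Let $L(U)\subset E$ be the set of positions of the non-zero vectors in a $D_0$-subspace $U$. The order is left invariant, so $L(gU)=gL(U)$.

We claim that $|L(U)|=\dim U$. By Lemma 3.2(3), multiplication by a non-zero element of $D_0$ does not change the position of a vector. A non-empty sum of vectors with distinct positions is non-zero. Hence vectors with distinct positions are independent, and $|L(U)|\le\dim U$.

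For the reverse inequality, Lemma 3.2(2) writes $D^k$ as a sum of one-dimensional $D_0$-spaces indexed by $E$. A non-zero vector has a non-zero component at its own position. So the projection of $U$ to the summands indexed by $L(U)$ is injective. This proves the claim.

Now $L(U_1\cap gU_2)\subset L(U_1)\cap gL(U_2)$. Since the action on $E$ is free, each pair in $L(U_1)\times L(U_2)$ is matched by at most one $g$. The inequality follows. □

## §4. The Case of Infinite Covolume

Throughout this section, $H$ is a finitely generated Kleinian group of infinite covolume. A *label set* is an $H$-set $X$ that is the disjoint union of finitely many orbits of parabolic fixed points and finitely many free orbits. For $Y\subset X$, let $\mathbb C[Y]_0$ be the space of finite linear combinations of points of $Y$ with coefficient sum zero.

**Definition 4.1.** A *sheet of weight $\rho$* is a pair $(S,Y)$ with the following properties. The group $S$ is an infinite, finitely generated subgroup of $H$, and $Y\subset X$ is a finite union of $S$-orbits. For every subgroup $S'$ of finite index in $S$, the $\mathbb C[S']$-module $\mathbb C[Y]_0$ is generated by at most $\rho\,[S:S']+1$ elements.

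A *crossing* of two sheets $(S_1,Y_1)$ and $(S_2,Y_2)$ is a triple $(h_1S_1,h_2S_2,x)$ with $x\in h_1Y_1\cap h_2Y_2$, such that the stabilizers of $x$ in $h_1S_1h_1^{-1}$ and $h_2S_2h_2^{-1}$ are infinite cyclic and intersect trivially. The crossing is *paired* if $h_1Y_1\cap h_2Y_2$ contains a point other than $x$.

Note that $H$ acts freely on the set of crossings. The goal of this section is the following inequality.

**Theorem 4.2.** *Two sheets of weights $\rho_1$ and $\rho_2$ have at most $2\rho_1\rho_2$ orbits of paired crossings.*

By Lemma 2.2(1) we may assume that $H$ is geometrically finite, with domain of discontinuity $\Omega\ne\emptyset$. We identify the free orbits in $X$ with distinct orbits in $\Omega$, so that $X\subset S^2$.

**Lemma 4.3.** *If $(h_1S_1,h_2S_2,x)$ is a crossing, then $x$ is an isolated point of $h_1Y_1\cap h_2Y_2$.*

*Proof.* Put $x=\infty$, and let $\tau_\alpha$ be a translation generating the stabilizer of $x$ in $S=h_\alpha S_\alpha h_\alpha^{-1}$. By Lemma 2.2(3), $S$ is geometrically finite, so its rank one parabolic point $\infty$ is doubly cusped [Ma, Chapter VI]. That is, the complement of some strip parallel to $\tau_\alpha$ is precisely invariant under $\langle\tau_\alpha\rangle$ in $S$. Each $S$-orbit meets this complement in at most one $\langle\tau_\alpha\rangle$-orbit. Hence $h_\alpha Y_\alpha-\{\infty\}$ lies in a wider strip.

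The translations $\tau_1,\tau_2$ generate a discrete group of rank two. So the two strips have bounded intersection. □

**Lemma 4.4.** *Suppose $x\in X$ is not in the closure of $\Sigma\subset X$. There is a function $\varphi:X\to[0,1]$ with $\varphi(x)=1$ and $\varphi|\Sigma=0$, such that*
$$\sum_{h\in H}|\varphi(hy)-\varphi(hz)|^2<\infty\qquad\text{for all }y,z\in X .$$

*Proof.* Fix $o\in\mathbb H^3$ and $z_0\in\Omega$, and give $S^2$ the chordal metric seen from $o$. We will define $\varphi$ as a Lipschitz function on $S^2$. It is enough to prove convergence when $z=z_0$, and $y$ is either a point of $\Omega$ or a chosen representative of a parabolic orbit in $X$.

The distance $t_h=|hy-hz_0|$ equals $2/\cosh d_h$, where $d_h$ is the distance from $h^{-1}o$ to the geodesic joining $y$ and $z_0$. If $y\in\Omega$, then the orbit of $o$ accumulates at neither end of this geodesic. So $t_h=O(e^{-d(o,ho)})$, and the series converges for any Lipschitz function by Lemma 2.2(4).

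Now let $y$ be a chosen parabolic point, with stabilizer $Q$. In the upper half-space with $y=\infty$, write $h^{-1}o=(w_h,s_h)$. Then
$$t_h=\frac{2s_h}{\sqrt{s_h^2+|w_h-z_0|^2}} .$$
The height $s_h$ depends only on the point $hy$, and we denote it by $s(hy)$. By geometric finiteness the heights are bounded, and each coset $hQ$ has a representative $h_0$ for which $|w_{h_0}|$ is uniformly bounded. For these representatives, $d(o,h_0o)=\log(1/s_{h_0})+O(1)$. By Lemma 2.2(4),
$$\sum_{y'\in Hy}s(y')^a<\infty\qquad\text{for some }a<2. \tag{4.1}$$
The denominator in the formula for $t_h$ is bounded below, since $z_0\in\Omega$. Writing $|q|$ for the Euclidean translation length of $q\in Q$, we therefore have
$$t_{h_0q}=O\!\left(\frac{s(h_0y)}{1+|q|}\right). \tag{4.2}$$

Choose a Lipschitz function $\psi:S^2\to[0,1]$ with $\psi(x)=1$ and $\psi|\Sigma=0$. For each parabolic point $y'\in X$, take the interval of radius $c\,s(y')^2$ about $\psi(y')$. By (4.1) we can choose $c>0$ so that the union $I$ of these intervals has measure less than $1/2$. Define
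$$\theta(u)=\frac{|[0,u]-I|}{|[0,1]-I|},\qquad \varphi=\theta\circ\psi .$$
The function $\theta$ is Lipschitz, fixes 0 and 1, and is constant on each of the intervals.

Put $s=s(h_0y)$. By (4.2), the term of the series for $h=h_0q$ vanishes unless $|q|=O(1/s)$. Since $Q$ has rank at most two, the coset $h_0Q$ contributes
$$O\Big(s^2\sum_{|q|=O(1/s)}(1+|q|)^{-2}\Big)=O\big(s^2\log(2+1/s)\big).$$
These contributions have finite sum by (4.1). □

We need two standard facts about von Neumann dimension [Lü, Chapters 1 and 8]. Let a group $H_0$ act freely on a set $E$ with $k$ orbits, so that $\ell^2(E)\subset\mathcal U(H_0)^k$. Let $W\subset\ell^2(E)$ be a closed invariant subspace, with orthogonal projection $p$. First,
$$\dim_{H_0}W=\sum_{e\in H_0\backslash E}\|p\delta_e\|^2 .$$
Second, if $W$ is the closed span of vectors that lie in a left $\mathcal U(H_0)$-submodule with $m$ generators, then $\dim_{H_0}W\le m$.

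*Proof of Theorem 4.2.* Let $\mathcal C$ be a union of $m$ orbits of paired crossings, and put $J=\mathbb C[X]_0$. For $\omega=(h_1S_1,h_2S_2,x)\in\mathcal C$, call $(h_1S_1,h_2S_2)$ the *type* of $\omega$. Choose a point $y\ne x$ in $h_1Y_1\cap h_2Y_2$, and put $\xi_\omega=x-y\in J$. By Lemmas 4.3 and 4.4, choose a function $\varphi_\omega$ as in Lemma 4.4 which equals 1 at $x$ and vanishes on the rest of $h_1Y_1\cap h_2Y_2$. Since $H$ acts freely on $\mathcal C$, these choices can be made equivariantly.

Extending the functions linearly gives an $H$-equivariant linear map
$$\Phi:J\to\ell^2(\mathcal C),\qquad \Phi(\xi)(\omega)=\varphi_\omega(\xi).$$
Put $c_\omega=\Phi(\xi_\omega)$. Then $c_\omega(\omega)=1$. Among the other crossings of the same type as $\omega$, the function $c_\omega$ is non-zero on at most one, namely the one at $y$, where its value is $-1$.

Fix $\eta>0$. For a representative $\omega$ of each of the $m$ orbits, choose a finite subset of $\mathcal C$ outside which the sum of $|c_\omega|^2$ is less than $\eta$. By Lemma 2.2(2), there is a normal subgroup $H_0$ of finite index with two properties:

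(a) if $\omega'$ lies in the finite set chosen for $\omega$ and has a different type, then for some $\alpha$ the $\alpha$-th cosets of $\omega$ and $\omega'$ lie in different $H_0$-orbits;

(b) $d_\alpha=[S_\alpha:S_\alpha\cap H_0]\ge1/\eta$ for $\alpha=1,2$.

Use the notation of Section 3. By Lemma 3.2(2),
$$D\otimes_{\mathbb C[H]}J=D_0\otimes_{\mathbb C[H_0]}J .$$
This space has finite dimension, because $J$ is finitely generated. Let $U_\alpha$ be the $D_0$-span in it of the image of $\mathbb C[Y_\alpha]_0$. By Definition 4.1,
$$\dim U_\alpha\le\rho_\alpha d_\alpha+1\le(\rho_\alpha+\eta)d_\alpha. \tag{4.3}$$

For $g\in\overline H$, let $\mathcal C_g$ be the set of crossings in $\mathcal C$ with $h_1\in H_0S_1$ and $h_2\in gH_0S_2$. It is $H_0$-invariant, and we let $k_g$ be its number of $H_0$-orbits. Each $H$-orbit in $\mathcal C$ contains $d_1$ orbits of $H_0$ satisfying the condition on $h_1$. Each of these satisfies the condition on $h_2$ for $d_2$ values of $g$. Thus
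$$\sum_{g\in\overline H}k_g=m\,d_1d_2. \tag{4.4}$$

For $\omega\in\mathcal C_g$, let $c'_\omega$ be the restriction of $c_\omega$ to $\mathcal C_g$. By (a), equivariance, and the normality of $H_0$, we have $\|c'_\omega\|^2\le2+\eta$. Let $W\subset\ell^2(\mathcal C_g)$ be the closed span of these vectors, and let $p$ be the projection onto $W$. Then
$$1=\langle c'_\omega,\delta_\omega\rangle=\langle c'_\omega,p\delta_\omega\rangle\le\sqrt{2+\eta}\;\|p\delta_\omega\|,$$
so $\dim_{H_0}W\ge k_g/(2+\eta)$.

On the other hand, $\Phi$ followed by restriction to $\mathcal C_g$ extends to a $D_0$-linear map
$$D_0\otimes_{\mathbb C[H_0]}J\to\mathcal U(H_0)^{k_g}.$$
For $\omega\in\mathcal C_g$, the vector $1\otimes\xi_\omega$ lies in $U_1\cap gU_2$ and is sent to $c'_\omega$. Hence
$$\dim(U_1\cap gU_2)\ge\dim_{H_0}W\ge\frac{k_g}{2+\eta}.$$
Sum over $g$, and apply Lemma 3.3, (4.3) and (4.4). This gives $m\le(2+\eta)(\rho_1+\eta)(\rho_2+\eta)$. Now let $\eta\to0$. □

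## §5. The Case of Large Volume

In this section we prove Theorem 1.1. Assume for a contradiction that there are manifolds $M^i$ with $\operatorname{vol}(M^i)\to\infty$, each having two infinite exceptional slopes at distance at least 3.

Let $T^i$ be the boundary of the thin part of the relevant cusp of $M^i$. Both slopes have length at most 6 on $T^i$, so $T^i$ has area at most 12. The length of its shortest loop is determined by $\mu$. Hence these tori have bounded diameter.

Take base points on $T^i$, and pass to a subsequence converging geometrically to $M^\infty=\mathbb H^3/\Gamma$. The tori $T^i$ converge to the boundary $T$ of the thin part of a rank two cusp. The volume of $M^\infty$ is infinite, since otherwise the $M^i$ would eventually be Dehn fillings of $M^\infty$ and have bounded volume. For these facts, and those about geometric convergence used below, see [Th, Chapters 5, 6] and [CEG].

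Let $B,C$ be the constants of Lemma 2.4. Let $C'$ be an upper bound for the size of a $\min(1,\mu)$-separated set in a ball of radius $B+1$ in $\mathbb H^3$. Fix an integer $k\ge40\,C(1+C')$.

Let $M^{\infty\circ}$ be $M^\infty$ with the thin parts of its cusps, of either rank, removed. In $M^{\infty\circ}$ choose compact connected submanifolds
$$T\subset N_0\subset N_1\subset\dots\subset N_{k+1}=N,$$
each containing the $10B$-neighborhood of the preceding one, and with each frontier $\operatorname{Fr}N_j$ lying in the thick part. This is possible because the Margulis tubes are relatively compact and locally finite, so we can include each tube that we meet in its entirety.

Let $H$ be the image of $\pi_1(N)$ in $\Gamma$. It is a finitely generated Kleinian group of infinite covolume. Let $\widetilde N\subset\mathbb H^3$ be the corresponding regular cover of $N$, with covering group $H$.

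For large $i$, a large compact neighborhood of $N$ embeds almost isometrically in $M^i$. Each cusp of $M^\infty$ meeting $N$ corresponds to a cusp of $M^i$, or to a tube whose radius tends to infinity with $i$. Let $\mathcal T$ consist of these tubes and all the cusps of $M^i$.

Fix a large $i$, and write $M=M^i$. After a small adjustment of the embedding we may regard $N$ as a subset of $M^\circ$, with $T=T^i$ and $N\cap\partial M^{\infty\circ}=N\cap\partial M^\circ$. The distortion of lengths is as small as we like, and does not affect the estimates below.

The group $H$ is finitely presented [Sc]. So the kernel of $\pi_1(N)\to H$ is normally generated by finitely many loops, and these are null-homotopic in a compact part of $M^\infty$. Taking $i$ large enough, we may therefore assume that
$$\pi_1(N)\to\pi_1(M)\ \text{ factors through a homomorphism }\ \iota:H\to\pi_1(M).$$

Apply Lemmas 2.1 and 2.4 to the two slopes, obtaining $F_\alpha$, $n_\alpha$ and $f^\circ_\alpha:F^\circ_\alpha\to M^\circ$. Perturb the maps so that they are transverse to each other, in the interior and on the boundary. Then
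$$Z=\{(p_1,p_2)\in F_1^\circ\times F_2^\circ: f_1^\circ(p_1)=f_2^\circ(p_2)\}$$
is a compact 1-manifold, with boundary in $\partial F_1^\circ\times\partial F_2^\circ$.

Say that a cell is *near* $\operatorname{Fr}N_j$ if its image meets the $2B$-neighborhood of $\operatorname{Fr}N_j$. No cell is near two frontiers. By Lemma 2.4(4), we can fix $j\in\{1,\dots,k\}$ such that, for both $\alpha$, at most $2Cn_\alpha/k$ cells of $F^\circ_\alpha$ are near $\operatorname{Fr}N_j$.

Form the union of the cells of $F_\alpha^\circ$ whose images meet $N_j$. Let $G_\alpha$ consist of those components of this union which contain a good curve. Then $G_\alpha$ contains all the good curves, and it is mapped into $N$.

We now define a label set $X$ for $H$. It consists of two kinds of points:

(i) the centers of the horospheres covering $\partial M^{\infty\circ}$ that meet $\widetilde N$;

(ii) the points of $\mathbb H^3$ within distance 1 of $\widetilde N$ that lie over a fixed maximal 1-separated subset of $\operatorname{Fr}N_j$.

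There are finitely many $H$-orbits. Each point is a parabolic fixed point of $H$ or has trivial stabilizer. The points of the second kind are $\min(1,\mu)$-separated.

Let $G$ be a component of $G_\alpha$, and let $S$ be the image of $\pi_1(G)$ in $H$. Let $\widetilde G$ be the regular cover of $G$ with group $S$, so that $f^\circ_\alpha$ lifts to $\widetilde G\to\widetilde N$. Each component of the preimage of $G\cap\partial F^\circ_\alpha$ is mapped into a horosphere. *Label* it by the center of that horosphere.

Next consider a cell of $\widetilde G$ whose image meets the preimage of $\operatorname{Fr}N_j$. For each point $z$ of the second kind within distance 1 of its image, mark a new point in the interior of the cell and label it $z$. Do this $S$-equivariantly. Each cell receives at most $C'$ marked points.

Let $Y\subset X$ be the set of all labels occurring on $\widetilde G$. Let $A\subset G$ be the union of $G\cap\partial F^\circ_\alpha$ and the marked points, and put
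$$\rho(G)=-\chi(G)+\chi(A).$$

**Lemma 5.1.** *$(S,Y)$ is a sheet of weight $\rho(G)$. The sum of $\rho(G)$ over the components of $G_\alpha$ is at most $\frac{11}{10}n_\alpha$.*

*Proof.* The group $S$ is infinite because $G$ contains a good curve. Let $S'$ have finite index in $S$, and let $A'$ be the preimage of $A$ in $G'=\widetilde G/S'$. Both $G'$ and $G'-A'$ are connected. So $G'$ is homotopy equivalent, relative to $A'$, to a complex obtained from $A'$ by attaching 1-cells and a single 2-cell. The number of 1-cells is
$$1-\chi(G')+\chi(A')=1+[S:S']\,\rho(G).$$
Their lifts generate $H_1(\widetilde G,\widetilde A;\mathbb C)$ over $\mathbb C[S']$. Since $\widetilde G$ is connected, taking labels of endpoints maps this module onto $\mathbb C[Y]_0$. This proves the first assertion.

Let $G^c$ be the closure of $F_\alpha^\circ-G_\alpha$. The 1-manifolds $G_\alpha\cap G^c$ and $G_\alpha\cap\partial F^\circ_\alpha$ have the same endpoints, and hence the same number $a$ of arc components. Therefore
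$$-\chi(G_\alpha)+a=-\chi(F_\alpha^\circ)+\chi(G^c).$$
Since $F^\circ_\alpha$ has no disk components, a disk component of $G^c$ contains a cell adjacent to $G_\alpha$. The image of that cell misses $N_j$, so the cell is near $\operatorname{Fr}N_j$. Thus $\chi(G^c)\le2Cn_\alpha/k$. There are at most $2CC'n_\alpha/k$ marked points. By Lemma 2.4(1) and the choice of $k$,
$$\sum_G\rho(G)\le\tfrac{21}{20}n_\alpha+\frac{2C(1+C')}{k}\,n_\alpha\le\tfrac{11}{10}n_\alpha .\qquad\square$$

The map $\pi_1(G)\to H$ need not be injective. The following weaker property is what we use.

**Lemma 5.2.** *Let $\beta\subset\widetilde G$ be a lift of a good curve $b$, with label $x$. Then no other component of $\widetilde A$ has label $x$. Consequently the stabilizer of $x$ in $S$ is the infinite cyclic group carried by $b$, and lifts of distinct good curves in $G$ have labels in distinct $S$-orbits.*

*Proof.* Suppose $\beta'$ also has label $x$, and let $\gamma$ be a path in $\widetilde G$ from a point $u\in\beta$ to $\beta'$. The horosphere centered at $x$ covers $T$, so it lies entirely in $\widetilde N$. We can thus close up the image of $\gamma$ along this horosphere to a loop in $\widetilde N$. By the existence of $\iota$, the projection of this loop is null-homotopic in $M$.

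Project $\gamma$ to $F_\alpha$, and lift it to the universal cover $\widetilde F_\alpha$. Its two ends are then mapped to the same horosphere in the universal cover of $M$. Since $b$ is good, they lie on the same lift of $b$. So we may extend $\gamma$ along $\beta'$ until it projects to a loop that is null-homotopic in $F_\alpha$.

Now $\gamma$ ends at $su$, for some $s\in S$ with $\iota(s)=1$. As $\beta'=s\beta$, the element $s$ fixes $x$. But $\iota$ is injective on the stabilizer of $x$, because $T$ is incompressible in $M$. Hence $s=1$ and $\beta'=\beta$. The remaining statements follow at once. □

Take components of $G_1$ and $G_2$, with sheets $(S_1,Y_1)$ and $(S_2,Y_2)$, and good curves $b_1$ and $b_2$ in them. Let $x_\alpha$ be the label of a lift of $b_\alpha$. By Lemma 5.2, every triple $(h_1S_1,h_2S_2,x)$ with
$$x\in h_1S_1x_1\cap h_2S_2x_2$$
is a crossing. Call these the crossings *belonging to* $(b_1,b_2)$. Again by Lemma 5.2, distinct pairs of good curves give distinct crossings.

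**Lemma 5.3.** *The crossings belonging to $(b_1,b_2)$ form $\Delta$ orbits under $H$, and all of them are paired.*

*Proof.* The group $H$ acts transitively on the horospheres in $\widetilde N$ that cover $T$. Fix the center $x$ of one of them, with stabilizer $P\cong\pi_1(T)$. By Lemma 5.2, the cosets $h_\alpha S_\alpha$ with $x\in h_\alpha S_\alpha x_\alpha$ form a copy of the $P$-set $P/\langle r_\alpha\rangle$. So the number of orbits is $|P/\langle r_1,r_2\rangle|=\Delta$.

Now fix one such crossing. Let $\widetilde G_\alpha$ be the cover of the component containing $b_\alpha$, and compose its map to $\widetilde N$ with $h_\alpha$. The labels on $\widetilde G_\alpha$ then form the set $h_\alpha Y_\alpha$. Let $\beta_\alpha\subset\widetilde G_\alpha$ be the line with label $x$. The images of $\beta_1$ and $\beta_2$ are invariant under independent translations of the horosphere. They therefore cross an odd number of times.

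Each of these intersections gives an endpoint of an arc of $Z$. Follow the arc. As long as its image remains in $N_j$, its two coordinates remain in $G_1$ and $G_2$. So it lifts to a pair of paths in $\widetilde G_1$ and $\widetilde G_2$ with a common image in $\widetilde N$.

Suppose one of the arcs reaches $\operatorname{Fr}N_j$. The common image is then within distance 1 of a label $z$ of the second kind. This $z$ labels marked points on both $\widetilde G_1$ and $\widetilde G_2$, so the crossing is paired.

Otherwise all the arcs lift completely. By parity, one of them ends on a pair of components $(\beta_1',\beta_2')\ne(\beta_1,\beta_2)$ of the preimages of $\partial F_1^\circ$ and $\partial F_2^\circ$. These components are mapped to a common horosphere, whose center $y$ lies in $h_1Y_1\cap h_2Y_2$. By Lemma 5.2 we have $y\ne x$, so again the crossing is paired. □

*Proof of Theorem 1.1.* Apply Theorem 4.2 to each pair consisting of a component of $G_1$ and a component of $G_2$, and add the inequalities. By Lemmas 2.4(2), 5.1 and 5.3,
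$$\Delta\left(\tfrac{19}{20}\right)^2n_1n_2\le2\left(\tfrac{11}{10}\right)^2n_1n_2 .$$
Thus $\Delta<2.7$, which contradicts $\Delta\ge3$. □

## §6. Seifert Fibered Fillings and Some Examples

Call a triple $(M,r_1,r_2)$ *admissible* if $M$ is hyperbolic and $r_1,r_2$ are infinite exceptional slopes with $\Delta(r_1,r_2)\ge3$. Triples are considered up to homeomorphism. The proof of the next lemma follows that of [Ag2, Theorem 4.1].

**Lemma 6.1.** *Every sequence of distinct admissible triples has a subsequence of the form $(M^*(t^i),r_1,r_2)$, where $(M^*,r_1,r_2)$ is admissible. Here $t^i$ denotes slopes on a fixed non-empty set of components of $\partial M^*-T_0$, each of which tends to infinity.*

*Proof.* A hyperbolic manifold has only finitely many exceptional slopes, so the sequence involves infinitely many manifolds. Their volumes are bounded by Theorem 1.1. By the theorem of Jørgensen and Thurston [Th], a subsequence has the form $M^*(t^i)$ and converges geometrically to $M^*$. We may assume that the distinguished torus is a fixed unfilled component $T_0$ of $\partial M^*$.

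The exceptional slopes have bounded length on $T_0$, so we may also assume that they do not depend on $i$. If $M^*(r_\alpha)$ were hyperbolic, its fillings along $t^i$ would be hyperbolic for large $i$. So $r_\alpha$ is exceptional for $M^*$. It is infinite because $M^*(r_\alpha)$ has a torus boundary component. □

**Theorem 6.2.** *There are finitely many admissible triples from which every admissible triple is obtained by Dehn filling some, possibly none, of the boundary tori other than $T_0$.*

*Proof.* Call an admissible triple *maximal* if it is not obtained in this way from one with more boundary tori. Theorem 1.1 bounds the number of boundary tori, so every admissible triple comes from a maximal one. By Lemma 6.1 there are only finitely many maximal triples. □

*Proof of Theorem 1.2.* Suppose that infinitely many triples satisfy the hypotheses but neither (1) nor (2). Apply Lemma 6.1 to them. Each $M^*(r_\alpha)$ contains an essential sphere, disk, annulus or torus. A sphere or disk in either would give $\Delta\le3$, by the bounds collected in [Go, Table 2.1]. So both manifolds are irreducible and boundary irreducible.

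We claim that $M^*(r_1)$ is annular. If not, it is toroidal, and the pieces of its torus decomposition that meet the boundary are hyperbolic, since a Seifert piece meeting the boundary would contain an essential annulus. These pieces remain hyperbolic when filled along $t^i$, for large $i$. Then $M^*(t^i)(r_1)$ has a hyperbolic piece and is not Seifert fibered, contrary to hypothesis.

By [GW1, Theorem 1.1] and [GW2, Theorem 1.1], $M^*$ is now one of $\mathcal M(1)$, $\mathcal M(-1/2)$ and $\mathcal M(-4)$. In each of these the two boundary tori are interchanged by a symmetry. By [MP, Theorem 1.2], each has exactly one pair of exceptional slopes at distance at least 4. The fillings of the remaining torus, along a slope $t$, are listed in [MP, Theorem 1.3]. Ignoring finitely many values of $t$, the Seifert fibered ones are as follows.

| $M^*$ | $\Delta$ | slope $r$ | $M^*(t)(r)$ is Seifert fibered when | base orbifold |
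|---|---|---|---|---|
| $\mathcal M(1)$ | 4 | $1$ | never | |
| | | $-3$ | $t=-1+1/n$ | $S^2(2,2,\lvert 2n+1\rvert)$ |
| $\mathcal M(-1/2)$ | 4 | $-4$ | $t=n$ | $S^2(2,3,\lvert 2n+1\rvert)$ |
| | | $0$ | $t=n$ | $S^2(2,3,\lvert 2n+7\rvert)$ |
| $\mathcal M(-4)$ | 5 | $-1/2$ | $t=n$ | $S^2(2,3,\lvert 2n+1\rvert)$ |
| | | $-3$ | $t=-1+1/n$ | $S^2(2,3,\lvert 2n+1\rvert)$ |

For the other values of $t$, again with finitely many exceptions, the filling is toroidal and not Seifert fibered. The Seifert fibered fillings in the case of $\mathcal M(1)$ have finite fundamental group, so that case does not occur. The other two cases give (1) and (2) for large $i$, which is a contradiction.

Conversely, for large $|n|$ the manifolds in (1) and (2) are hyperbolic, and the last four orbifolds in the table are hyperbolic. So both cases occur infinitely often. □

We close with two consequences of Theorem 1.1.

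**Corollary 6.3.** *A hyperbolic manifold of volume greater than $V$ has at most four infinite exceptional slopes on any boundary torus. If its first Betti number is at least 2, it has at most four exceptional slopes on any boundary torus.*

*Proof.* Distinct slopes at distance at most 2 have distinct images in the projective line over $\mathbb Z/3$, which has four points. If $b_1(M)\ge2$, then every filling has infinite fundamental group. □

Let $\phi$ be an orientation preserving homeomorphism of a compact orientable surface with negative Euler characteristic. Let $\tau_\gamma$ be the Dehn twist along an essential simple closed curve $\gamma$. Let $M_{\phi,\gamma}$ be the exterior of $\gamma$ in the mapping torus of $\phi$, where $\gamma$ lies on a fiber. For closed surfaces and pseudo-Anosov $\phi$, Fathi [Fa] showed that the set of integers $n$ for which $\tau_\gamma^n\phi$ is not pseudo-Anosov has diameter at most 6, and Boyer, Gordon and Zhang [BGZ1] improved this to 5.

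**Corollary 6.4.** *If $M_{\phi,\gamma}$ is hyperbolic and has volume greater than $V$, then the set of integers $n$ for which $\tau_\gamma^n\phi$ is not isotopic to a pseudo-Anosov map has diameter at most 2.*

*Proof.* The mapping tori of $\tau_\gamma^n\phi$ and $\tau_\gamma^{n'}\phi$ are fillings of $M_{\phi,\gamma}$ at distance $|n-n'|$. They have infinite fundamental groups, and each is hyperbolic exactly when its monodromy is isotopic to a pseudo-Anosov map. Apply Theorem 1.1. □
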